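\documentclass[10pt,reqno,a4paper]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,tikz}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\St}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\vp}{\varphi}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\Div}{div}

\title[Compressible Navier--Stokes equations with $\gamma>5/4$]{Weak solutions to the compressible Navier--Stokes equations\\ with adiabatic exponent above $5/4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

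\begin{document}

\begin{abstract}
We consider the isentropic compressible Navier--Stokes equations with constant viscosities in a bounded three-dimensional domain. The theory of Lions and Feireisl provides global weak solutions for large data when the adiabatic exponent satisfies $\gamma>3/2$, which leaves out air ($\gamma=7/5$). We prove existence for every $\gamma>5/4$ and all data of finite energy. The new ingredient is an interior estimate of the density in the Marcinkiewicz space $M^{\gamma+1/4}$, valid for every $\gamma>1$. It is obtained with test functions that solve a Monge--Amp\`ere equation and whose spatial Hessian is then truncated. The range $1<\gamma\le5/4$ is not covered.
\end{abstract}

\maketitle

\section{Introduction}

This paper deals with the motion of a viscous isentropic gas in a bounded domain $\Omega\subset\R^3$. In $Q_T=(0,T)\times\Omega$, the density $\rho$ and the velocity $u$ solve
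\begin{equation}\label{NS}
\left\{
\begin{array}{ll}
\partial_t\rho+\Div(\rho u)=0 & \mbox{in } Q_T,\\[1mm]
\partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P(\rho)=\mu\Delta u+(\lambda+\mu)\nabla\Div u & \mbox{in } Q_T,\\[1mm]
u=0 & \mbox{on } (0,T)\times\partial\Omega,\\[1mm]
\rho(0)=\rho_0,\quad (\rho u)(0)=m_0 & \mbox{in }\Omega,
\end{array}\right.
\end{equation}
where
\begin{enumerate}
\item[H1.] the viscosities are constants with $\mu>0$ and $3\lambda+2\mu\ge0$;
\item[H2.] $P(\rho)=a\rho^\gamma$, with $a>0$ and $\gamma>1$;
\item[H3.] the initial data have finite energy, with no restriction on their size.
\end{enumerate}
The question is for which $\gamma$ a global weak solution exists. A gas whose molecules have $f$ degrees of freedom has $\gamma=1+2/f$. Thus $\gamma=5/3$ for monatomic gases, $\gamma=7/5$ for air, and $\gamma=4/3$ for rigid nonlinear molecules.

\subsection{Background}

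For general data in three dimensions, the two basic results are the following.
\begin{enumerate}
\item[E1.] Weak solutions exist if $\gamma\ge9/5$ (Lions \cite{L}).
\item[E2.] Weak solutions exist if $\gamma>3/2$ (Feireisl, Novotn\'y and Petzeltov\'a \cite{FNP}, building on \cite{F1}).
\end{enumerate}
The theory has since been extended to non-monotone pressures and to anisotropic viscosities \cite{F2,BJ}, but with exponents above $3/2$. Among the values $1+2/f$ with $f\ge3$, only the monatomic one is covered by E2.

The restriction has a single origin. The energy controls $\rho$ in $L^\infty(0,T;L^\gamma)$ and $u$ in $L^2(0,T;L^6)$. These bounds prevent $\rho u\otimes u$ from concentrating only if $\gamma>3/2$. The classical pressure estimate, which bounds $\rho$ in $L^{\gamma+\theta}(Q_T)$ for $\theta=\frac23\gamma-1$, stops giving information at the same point.

Smaller exponents have been reached in other settings.
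\begin{enumerate}
\item[S1.] Jiang and Zhang \cite{JZ1,JZ2} treat every $\gamma>1$ for spherically symmetric and axisymmetric flows.
\item[S2.] Plotnikov and Weigant treat $\gamma=1$ in two dimensions \cite{PW1}, and steady three-dimensional flows with $\gamma>1$ \cite{PW2}.
\item[S3.] Vasseur and Yu \cite{VY} obtain weak solutions below $3/2$ for a different system, in which the viscosity is proportional to the density.
\item[S4.] Measure-valued solutions, in which concentration defects are allowed, exist in the whole range \cite{FGSW}.
\end{enumerate}
For \eqref{NS} itself with $\gamma\le3/2$, Hu \cite{H1,H2} has studied the concentration of the kinetic energy and has bounded the dimension of the set where it can occur. To the best of our knowledge, existence of weak solutions for general data was not known for any $\gamma<3/2$.

For the inviscid equations there is an estimate that does not deteriorate as $\gamma$ decreases. Serre \cite{S} observed that the Euler system expresses the vanishing of the space-time divergence of a positive semidefinite tensor. Testing with the gradient of a convex solution of a Monge--Amp\`ere equation, he bounded $\rho^{1/3}P(\rho)$ in $L^1$. Viscosity destroys the positivity of the tensor. The viscous stress is only square integrable, and it is paired with a Hessian which is only bounded in $L^1$.

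\subsection{Our results}

We show that a part of Serre's gain survives in the presence of viscosity. For every $\gamma>1$ and every compact set $\Sigma\subset Q_T$, weak solutions satisfy
\begin{equation}\label{intro}
|\{(t,x)\in\Sigma:\ \rho>\ell\}|\le C\,\ell^{-\gamma-\frac14}\qquad\mbox{for all }\ell>0,
\end{equation}
with a constant controlled by the energy. When $\gamma+\frac14>\frac32$, this excludes the concentration of $\rho u\otimes u$. As a consequence, \emph{problem \eqref{NS} has a global weak solution for every $\gamma>5/4$}. The precise statements are Theorems \ref{main} and \ref{marc}. The situation is summarized below.

\begin{center}
\begin{tikzpicture}
\draw[dotted,thick] (0,0)--(2.75,0);
\draw[line width=2pt] (2.75,0)--(5.5,0);
\draw[->] (5.5,0)--(10.5,0) node[below]{$\gamma$};
\fill (0,0) circle (2pt) node[below]{$1$};
\fill (2.75,0) circle (2pt) node[below]{$\frac54$};
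\fill (3.67,0) circle (2pt) node[below]{$\frac43$};
\fill (4.4,0) circle (2pt) node[below]{$\frac75$};
\fill (5.5,0) circle (2pt) node[below]{$\frac32$};
\fill (8.8,0) circle (2pt) node[below]{$\frac95$};
\node[above] at (1.37,0.05) {\small not covered};
\node[above] at (4.12,0.05) {\small this paper};
\node[above] at (7.15,0.05) {\small E2};
\node[above] at (9.6,0.05) {\small E1};
\end{tikzpicture}
\end{center}

The scheme of the proof of \eqref{intro} resembles one in the work of Latorre, Magliocca and Segura de Le\'on on elliptic equations with a superlinear gradient term and measure data \cite[Subsection 3.3]{LMS}, which in turn refines arguments of \cite{GMP} and \cite{BBG}. In that problem the obvious test function gives an inequality that cannot be closed. The authors use a modified one, which acts on a superlevel set and is truncated at a free height, and they keep track of how the estimate depends on the height. A Marcinkiewicz bound follows by separating the points where the truncation is active from the others and then optimizing the height.

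We also truncate and optimize the height, but here the object to be truncated is a second derivative. This requires three observations.
\begin{enumerate}
\item[1.] The Moreau envelope \cite{M} in the space variables cuts the spatial Hessian at a height $K$, and it preserves the lower bound on which Serre's argument rests.
\item[2.] Taking the envelope displaces the set where the Hessian is large. The displacement can be compensated in advance, by letting the right-hand side of the Monge--Amp\`ere equation depend on the gradient.
\item[3.] If that right-hand side differs from a constant by $O(1/K)$ in $L^1$, then the truncated Hessian is bounded in $L^2$ independently of $K$. The viscous term is then controlled by the energy.
\end{enumerate}
Once \eqref{intro} is available, we pass to the limit by the method of Lions and Feireisl. That part contains no new idea. We write it out because the usual presentations assume $\gamma>3/2$.

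\subsection{Plan of the paper}

Section 2 contains the assumptions, the main statements and the known results that we use. The test functions are built in Section 3, where the a priori estimates are derived. Section 4 proves compactness and existence. In Section 5 we record the summability gained by arbitrary weak solutions.

\section{Assumptions and statement of results}

\subsection{Notation}

The symbols $\nabla$, $\nabla^2$, $\Delta$ and $\Div$ refer to the space variables, while $D=(\partial_t,\nabla)$ and $D^2$ refer to space-time. For a vector field, $(\nabla u)_{ij}=\partial_ju_i$. Functions on $\T^4=\R^4/\mathbb Z^4$ are identified with periodic functions of $(t,x)\in\R\times\R^3$. For $\vp$ of class $C^2$ and $\xi\in\R^3$ we set
\[
\cQ_\vp(\xi)=D^2\vp\,(1,\xi)\cdot(1,\xi)=\vp_{tt}+2\,\xi\cdot\nabla\vp_t+\nabla^2\vp\,\xi\cdot\xi .
\]
The Lebesgue measure of $V$ is $|V|$. The Marcinkiewicz space $M^q(\Sigma)$ consists of the functions $v$ with $\sup_{\ell>0}\ell^q|\{|v|>\ell\}\cap\Sigma|<\infty$. We write $C_w([0,T];X)$ for the weakly continuous functions with values in $X$. On $\R^3$ we use the operators $\cA=\nabla\Delta^{-1}$ and $\cR=(\partial_i\partial_j\Delta^{-1})_{i,j}$. Finally,
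\[
\St(u)=\mu\nabla u+(\lambda+\mu)(\Div u)I,\qquad \nu=\lambda+2\mu>0 .
\]

\subsection{Assumptions}

Throughout the paper $\Omega$ is a bounded domain with smooth boundary, $T>0$ is arbitrary, and H1 holds. In order to include the approximating problems, we consider the pressures
\begin{equation}\label{Pdelta}
P_\delta(\rho)=a\rho^\gamma+\delta\rho^2,\qquad 0\le\delta\le1,
\end{equation}
and the corresponding energies
\[
E_\delta(\rho,m)=\int_\Omega\Big(\frac{|m|^2}{2\rho}+\frac a{\gamma-1}\rho^\gamma+\delta\rho^2\Big)dx .
\]
Where $\rho=0$, the quotient $|m|^2/\rho$ is $0$ if $m=0$ and $+\infty$ otherwise. The initial data satisfy
\begin{equation}\label{data}
\rho_0\ge0,\qquad E_\delta(\rho_0,m_0)<\infty .
\end{equation}

\subsection{Notion of solution}

We use the standard notion of renormalized weak solution with finite energy.

\begin{Definition}\label{def}
A pair $(\rho,u)$ is a weak solution to \eqref{NS} with pressure $P_\delta$ if the following holds.
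\begin{enumerate}
\item $\rho\ge0$, $\rho\in C_w([0,T];L^\gamma(\Omega))$, $u\in L^2(0,T;H_0^1(\Omega))$ and $\rho u\in C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}(\Omega))$. The initial values of $\rho$ and $\rho u$ are $\rho_0$ and $m_0$.
\item After extending $\rho$ and $u$ by zero, the continuity equation holds in $\cD'((0,T)\times\R^3)$, and so does
\begin{equation}\label{ren}
\partial_t\beta(\rho)+\Div(\beta(\rho)u)+\big(\rho\beta'(\rho)-\beta(\rho)\big)\Div u=0
\end{equation}
for every $\beta\in C^1([0,\infty))$ which is constant for large arguments.
\item The momentum equation holds in $\cD'(Q_T)$.
\item For almost every $t\in(0,T)$,
\begin{equation}\label{energy}
E_\delta\big(\rho(t),\rho u(t)\big)+\int_0^t\!\!\int_\Omega\St(u):\nabla u\le E_\delta(\rho_0,m_0).
\end{equation}
\end{enumerate}
\end{Definition}

\subsection{Main results}

\begin{Theorem}[Existence]\label{main}
Let $\gamma>\frac54$ and let $(\rho_0,m_0)$ satisfy \eqref{data} with $\delta=0$. Then problem \eqref{NS} with $P(\rho)=a\rho^\gamma$ has a weak solution.
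\end{Theorem}

The estimate behind this theorem uses neither a pressure law nor the form of the viscous stress.

\begin{Theorem}[Marcinkiewicz estimate]\label{marc}
Let $\rho\ge0$, $P\ge0$, a vector field $u$ and a matrix field $\St$ be measurable on $Q_T$, with
\[
\cE=\int_{Q_T}\big(\rho+\rho|u|^2+P\big)+\|\St\|_{L^2(Q_T)}<\infty .
\]
Assume that
\begin{equation}\label{cons}
\partial_t\rho+\Div(\rho u)=0,\qquad \partial_t(\rho u)+\Div(\rho u\otimes u)+\nabla P=\Div\St\qquad\mbox{in }\cD'(Q_T).
\end{equation}
Then for every compact set $\Sigma\subset Q_T$ there is a constant $C$, depending only on $\Sigma$ and $Q_T$, such that
\begin{equation}\label{marc-est}
|\{(t,x)\in\Sigma:\ \rho>\ell,\ P>j\}|\le C\,\frac{\cE^{5/4}}{j\,\ell^{1/4}}\qquad\mbox{for all }\ell,j>0 .
\end{equation}
\end{Theorem}

\subsection{Connection among the exponents}

This subsection is informal and is not used in the proofs. It explains where $1/4$ comes from.

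Testing \eqref{cons} with $D\vp$ gives, up to terms of lower order,
\[
\int\big(\rho\,\cQ_\vp(u)+P\Delta\vp\big)=\int\St:\nabla^2\vp .
\]
If $D^2\vp\ge-I$, the negative part of the left-hand integrand is controlled by the energy. We therefore want $D^2\vp$ to be large on $V=\{\rho>\ell\}$. Suppose that on $V$ it has size $K$ in the space directions and size $\Lambda$ in time. This uses an amount $\eta=|V|K^3\Lambda$ of the integral of $\det(I+D^2\vp)$, which equals $1$ for a periodic $\vp$. The contribution of $V$ to the left-hand side is at least
\[
|V|\min\{K\ell^\gamma,\Lambda\ell\}=\min\{K\ell^\gamma|V|,\ \eta\,\ell K^{-3}\}.
\]
If the right-hand side is bounded, we can take $K^3\approx\eta\ell$ and obtain $|V|\lesssim\ell^{-\gamma}/K$.

Without viscosity the choice $\eta\approx1$ is allowed. Then $K\approx\ell^{1/3}$, which is Serre's exponent. With viscosity we need to control $\|\nabla^2\vp\|_{L^2}^2$, which after the truncation is of order $1+K\eta$. This leads to $\eta\approx1/K$ and $K\approx\ell^{1/4}$.

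\subsection{Our starting point}

We rely on four known results. The first one provides the approximate solutions.

\begin{Proposition}[{\cite{F2}, \cite[Chapter 7]{F3}}]\label{approx}
Let $1<\gamma\le2$ and $0<\delta\le1$, and assume \eqref{data}. Then \eqref{NS} with pressure $P_\delta$ has a weak solution.
\end{Proposition}

Indeed, these references prove existence for every $P\in C^1([0,\infty))$ with $P(0)=0$ and $c^{-1}z^{b-1}-c\le P'(z)\le cz^{b-1}+c$ for some $c>0$ and $b>3/2$. The function $P_\delta$ satisfies this with $b=2$.

The second result concerns the periodic Monge--Amp\`ere equation.

\begin{Proposition}[\cite{Li,CE,C1,C2}]\label{MA}
Let $G\ge1$. There exist $\alpha\in(0,1)$ and $C_G>0$, depending only on $G$, with the following property. If $h\in C^{0,\alpha}(\T^4)$, $G^{-1}\le h\le G$ and $\int_{\T^4}h=1$, there is a unique $\psi\in C^2(\T^4)$ such that
\[
\det(I+D^2\psi)=h,\qquad I+D^2\psi>0,\qquad\int_{\T^4}\psi=0 .
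\]
Moreover $\|\psi\|_{C^{1,\alpha}}\le C_G$, and $\|\psi\|_{C^{2,\alpha}}$ is bounded in terms of $G$ and $\|h\|_{C^{0,\alpha}}$.
\end{Proposition}

Solvability is proved in \cite{Li,CE}. The two bounds are Caffarelli's interior estimates \cite{C1,C2} for the convex function $\frac12|z|^2+\psi(z)$ on $\R^4$. They are uniform because $|\psi|$ is bounded by an absolute constant, so that the sections of a fixed large height are comparable to balls.

The last two results are standard tools for compressible flows.

\begin{Proposition}[{\cite{DL}, \cite[Chapter 4]{F3}}]\label{transport}
Let $u\in L^2(0,T;H_0^1(\Omega))$, and extend all functions by zero outside $\Omega$.
\begin{enumerate}
\item If $0\le b\in L^\infty(Q_T)$, $d\in L^2(Q_T)$ and $\partial_tb+\Div(bu)=d$ in $\cD'((0,T)\times\R^3)$, then for every $\beta\in C^1([0,\infty))$
\[
\partial_t\beta(b)+\Div(\beta(b)u)+\big(b\beta'(b)-\beta(b)\big)\Div u=\beta'(b)\,d .
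\]
\item If $\gamma>\frac65$ and $0\le\rho\in C_w([0,T];L^\gamma(\Omega))$ satisfies condition (2) of Definition \ref{def}, then $\rho\in C([0,T];L^1(\Omega))$.
\end{enumerate}
\end{Proposition}

\begin{Proposition}[{\cite[Lemma 3.4]{FNP}}]\label{comm}
Let $v_n\rightharpoonup v$ in $L^{p_1}(\R^3)$ and $w_n\rightharpoonup w$ in $L^{p_2}(\R^3)$, where $p_1,p_2<\infty$ and $\frac1{p_1}+\frac1{p_2}=\frac1p<1$. Then
\[
w_n\cR_{ij}[v_n]-v_n\cR_{ij}[w_n]\rightharpoonup w\cR_{ij}[v]-v\cR_{ij}[w]\qquad\mbox{in }L^p(\R^3).
\]
\end{Proposition}

\section{A priori estimates}

\subsection{The truncated test function}

The following lemma is the core of the paper. The essential point is that the constant in (iii) depends neither on $V$ nor on $K$.

\begin{Lemma}\label{test}
Let $V\subset\T^4$ be compact with $|V|>0$, and let $K\ge10$. There exists $\vp\in C^2(\T^4)$ such that:
\begin{enumerate}
\item[(i)] $|D\vp|\le2$ and $-2I\le\nabla^2\vp\le KI$;
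\item[(ii)] $\cQ_\vp(\xi)+1+2|\xi|^2\ge0$ at every point and for every $\xi\in\R^3$;
\item[(iii)] $\|\nabla^2\vp\|_{L^2(\T^4)}\le C$, where $C$ is an absolute constant;
\item[(iv)] at each point of $V$, at least one of the following holds:
\[
\Delta\vp+6\ge\frac K2,\qquad\mbox{or}\qquad \cQ_\vp(\xi)+1+2|\xi|^2\ge\frac1{16K^4|V|}\quad\mbox{for all }\xi\in\R^3 .
\]
\end{enumerate}
\end{Lemma}

\begin{proof}
\emph{Step 1: a Monge--Amp\`ere equation depending on the gradient.}
Take a smooth function $\chi:\T^4\to[0,1]$ with $\chi=1$ on $V$ and $\int_{\T^4}\chi\le2|V|$. Put
\[
g=1+\frac{\chi}{K|V|},\qquad\mbox{so that}\qquad g\ge1,\quad \int_{\T^4}(g-1)\le\frac2K .
\]
Let $\alpha$ and $C_G$ be given by Proposition \ref{MA} for $G=\max g$. The set
\[
\mathcal C=\Big\{v\in C^{1,\alpha}(\T^4):\ \int_{\T^4}v=0,\ \|v\|_{C^{1,\alpha}}\le C_G\Big\}
\]
is convex and compact in $C^1(\T^4)$. For $v\in\mathcal C$ define
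\[
X_v(t,y)=\big(t,\ y+K^{-1}\nabla v(t,y)\big),\qquad h_v=\frac{g\circ X_v}{\int_{\T^4}g\circ X_v}.
\]
The functions $h_v$ are periodic, have mean $1$, lie between $G^{-1}$ and $G$, and form a bounded set in $C^{0,\alpha}$. Let $\Phi(v)$ be the solution given by Proposition \ref{MA} for $h=h_v$. Then $\Phi$ maps $\mathcal C$ into itself, and its image is bounded in $C^{2,\alpha}$.

If $v_n\to v$ in $C^1$, then $h_{v_n}\to h_v$ uniformly. By uniqueness, every $C^2$ limit point of $\Phi(v_n)$ equals $\Phi(v)$. Hence $\Phi$ is continuous, and by Schauder's theorem it has a fixed point $\psi\in C^2(\T^4)$. Writing $X=X_\psi$ and $M=I+D^2\psi$, we have
\begin{equation}\label{MAeq}
M>0,\qquad \det M=\kappa\,g\circ X,\qquad \kappa=\Big(\int_{\T^4}g\circ X\Big)^{-1}\le1 .
\end{equation}
The constants $\alpha$ and $C_G$ play no further role.

Along any line parallel to a coordinate axis, the corresponding derivative of $\psi$ is $1$-periodic, vanishes somewhere, and has derivative larger than $-1$. It is therefore bounded by $1$ in absolute value. Thus $|D\psi|\le2$.

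\emph{Step 2: truncation of the spatial Hessian.}
Define
\[
\vp(t,x)=\min_{y\in\R^3}\Big\{\psi(t,y)+\frac K2|x-y|^2\Big\}.
\]
The function in braces is uniformly convex in $y$, because $\nabla^2\psi>-I$. Its unique minimum point is characterized by $X(t,y)=(t,x)$. So $X$ is a bijection of $\R^4$ which commutes with integer translations. Its Jacobian satisfies
\begin{equation}\label{jac}
\det DX=\det\big(I+K^{-1}\nabla^2\psi\big)\ge(1-K^{-1})^3\ge\tfrac23 ,
\end{equation}
so $X$ induces a $C^1$ diffeomorphism of $\T^4$. The function $\vp$ is periodic and $(D\vp)\circ X=D\psi$. Hence $\vp\in C^2(\T^4)$, $|D\vp|\le2$, and
\begin{equation}\label{hess}
\big((D^2\vp)\circ X\big)\,DX=D^2\psi .
\end{equation}
From now on, $\psi$ and $M$ are evaluated at a point $(t,y)$, while $\vp$ and $g$ are evaluated at $X(t,y)$.

Let $\sigma_1,\sigma_2,\sigma_3>-1$ be the eigenvalues of $\nabla^2\psi$. The spatial block of \eqref{hess} reads $\nabla^2\vp\,(I+K^{-1}\nabla^2\psi)=\nabla^2\psi$. So the eigenvalues of $\nabla^2\vp$ are
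\begin{equation}\label{tau}
\tau_i=\frac{K\sigma_i}{K+\sigma_i}\in(-2,K),
\end{equation}
and $\tau_i$ is an increasing function of $\sigma_i$. This proves (i).

Given $\xi\in\R^3$, let $(1,\eta)=(DX)^{-1}(1,\xi)$ and $(w_0,w)=D^2\psi\,(1,\eta)$. Then $\xi=\eta+K^{-1}w$, and $D^2\vp\,(1,\xi)=(w_0,w)$ by \eqref{hess}. It follows that
\[
\cQ_\vp(\xi)=w_0+\xi\cdot w=\cQ_\psi(\eta)+K|\xi-\eta|^2 .
\]
Since $|\eta|^2\le2|\xi|^2+K|\xi-\eta|^2$, we obtain
\[
\cQ_\vp(\xi)+1+2|\xi|^2\ge\cQ_\psi(\eta)+1+|\eta|^2=M(1,\eta)\cdot(1,\eta).
\]
The minimum of the last expression over $\eta\in\R^3$ is the Schur complement of the spatial block of $M$. Therefore
\begin{equation}\label{schur}
\cQ_\vp(\xi)+1+2|\xi|^2\ge\Lambda:=\frac{\det M}{(1+\sigma_1)(1+\sigma_2)(1+\sigma_3)}>0\qquad\mbox{for all }\xi\in\R^3 .
\end{equation}
This proves (ii). The choice $\xi=0$ gives
\begin{equation}\label{tt}
\vp_{tt}\ge\Lambda-1>-1 .
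\end{equation}

\emph{Step 3: the alternative on $V$.}
Changing variables and using \eqref{jac}, we find $\int_{\T^4}(g-1)\circ X\le\frac32\int_{\T^4}(g-1)\le3/K$. Hence
\begin{equation}\label{kappa}
\kappa\ge1-\frac3K\ge\frac12 .
\end{equation}
Suppose that $X(t,y)\in V$. If some $\sigma_i\ge K$, then $\tau_i\ge K/2$, and so $\Delta\vp\ge K/2-4$ by \eqref{tau}. Otherwise $1+\sigma_i\le2K$ for all $i$. In that case \eqref{MAeq} and \eqref{kappa} give
\[
\Lambda\ge\frac{\kappa\,g}{8K^3}\ge\frac1{16K^4|V|}.
\]
Together with \eqref{schur}, this proves (iv).

\emph{Step 4: the $L^2$ bound.}
Let $W=\vp_{tt}+\Delta\vp$. We claim that
\begin{equation}\label{W}
W\ge-\frac{612}K\qquad\mbox{on }\T^4 .
\end{equation}
If some $\sigma_i>10$, then $\tau_i\ge10K/(K+10)\ge5$. By \eqref{tau} and \eqref{tt}, $W\ge5-4-1=0$.

If all $\sigma_i\le10$, then
\[
\tau_i=\sigma_i-\frac{\sigma_i^2}{K+\sigma_i}\ge\sigma_i-\frac{200}K .
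\]
The four positive numbers $\Lambda$, $1+\sigma_1$, $1+\sigma_2$, $1+\sigma_3$ have product $\det M\ge\kappa$. By \eqref{tt} and the inequality between the arithmetic and geometric means,
\[
W\ge\Lambda+\sum_{i=1}^3(1+\sigma_i)-4-\frac{600}K\ge4\kappa^{1/4}-4-\frac{600}K .
\]
Since $\kappa^{1/4}\ge\kappa\ge1-3/K$, claim \eqref{W} follows.

By periodicity $W$ has mean zero, so $\int_{\T^4}W^+=\int_{\T^4}W^-\le612/K$. On the other hand, \eqref{tt} and \eqref{tau} yield $(\Delta\vp-1)^+\le\min\{W^+,3K\}$. Therefore
\[
\int_{\T^4}\big((\Delta\vp-1)^+\big)^2\le3K\int_{\T^4}W^+\le1836 .
\]
Finally, $|\nabla^2\vp|\le\sum_i|\tau_i|\le\Delta\vp+12\le(\Delta\vp-1)^++13$, and (iii) is proved.
\end{proof}

\subsection{The Marcinkiewicz estimate}

\begin{proof}[Proof of Theorem \ref{marc}]
Fix $\zeta\in C_c^\infty(Q_T)$ with $0\le\zeta\le1$ and $\zeta=1$ on $\Sigma$. Fix also $L\ge1$ such that $\ov{Q_T}$ lies in an open cube of side $L$ with edges parallel to the axes. In this proof, constants depend only on $\zeta$ and $L$.

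Let $V$ be a compact subset of $\{(t,x)\in\Sigma:\rho>\ell,\ P>j\}$ with $|V|>0$. We claim that
\begin{equation}\label{twoterms}
\min\Big\{jK|V|,\ \frac\ell{K^4}\Big\}\le C_1\cE\qquad\mbox{for every }K>0 .
\end{equation}
For $K<10$ this is immediate, because $j|V|\le\int_{Q_T}P$.

Let $K\ge10$. Apply Lemma \ref{test} to the image of $L^{-1}V$ in $\T^4$, and replace the resulting function $\vp$ by $L^2\vp(\cdot/L)$. The new function satisfies (ii), (iv) and $\Delta\vp+6\ge0$, as well as
\begin{equation}\label{vpbounds}
\|D\vp\|_{L^\infty(Q_T)}+\|\nabla^2\vp\|_{L^2(Q_T)}\le C .
\end{equation}
We test the first equation in \eqref{cons} with $\zeta\vp_t$ and the second one with $\zeta\nabla\vp$. Both belong to $C_c^1(Q_T)$, so they are admissible. Adding the two identities, we get
\begin{align*}
\int_{Q_T}\zeta\big(\rho\,\cQ_\vp(u)+P\Delta\vp\big)
={}&\int_{Q_T}\zeta\,\St:\nabla^2\vp+\int_{Q_T}(\St-PI):(\nabla\vp\otimes\nabla\zeta)\\
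&-\int_{Q_T}\rho\,(\vp_t+u\cdot\nabla\vp)(\zeta_t+u\cdot\nabla\zeta).
\end{align*}
By \eqref{vpbounds}, the right-hand side is at most $C\cE$. Adding $\int_{Q_T}\zeta(\rho+2\rho|u|^2+6P)$ to both sides gives
\[
\int_{Q_T}\zeta\Big[\rho\big(\cQ_\vp(u)+1+2|u|^2\big)+P\big(\Delta\vp+6\big)\Big]\le C\cE .
\]
Both terms in the square bracket are nonnegative. By (iv), their sum is at least
\[
\min\Big\{\frac{jK}2,\ \frac\ell{16K^4|V|}\Big\}
\]
on $V$, where $\zeta=1$. Integrating over $V$, we obtain \eqref{twoterms}.

It remains to choose the height of the truncation. For $K=\big(\ell/(2C_1\cE)\big)^{1/4}$, the second entry of the minimum in \eqref{twoterms} equals $2C_1\cE$. So the first entry is at most $C_1\cE$, that is,
\[
|V|\le\frac{C_1\cE\,(2C_1\cE)^{1/4}}{j\,\ell^{1/4}} .
\]
Estimate \eqref{marc-est} follows from the inner regularity of the Lebesgue measure.
\end{proof}

\subsection{Estimates on the pressure and the kinetic energy}

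\begin{Proposition}\label{local}
Let $\gamma>1$, $0\le\delta\le1$, $0<\theta<\frac14$ and $q=\gamma+\theta$. Let $(\rho,u)$ be a weak solution with pressure $P_\delta$ and $E_\delta(\rho_0,m_0)\le E$. For every open interval $J\Subset(0,T)$ and every ball $B\Subset\Omega$,
\begin{gather}
\int_{J\times B}P_\delta(\rho)\,\rho^\theta\le C,\label{est1}\\
\|\rho u\|_{L^2(J;L^s(B))}\le C,\qquad s=\frac{2q}{q+1},\label{est2}\\
\int_{J\times B}\big(\rho|u|^2\big)^r\le C,\qquad r=\frac{5q}{3(q+1)} .\label{est3}
\end{gather}
The constant depends on $E$, $\theta$, $J$, $B$, $Q_T$ and $a,\gamma,\mu,\lambda$, but not on $\delta$.
\end{Proposition}

\begin{proof}
By \eqref{energy}, Theorem \ref{marc} applies with $P=P_\delta(\rho)$, $\St=\St(u)$ and $\cE\le C$. Since $P_\delta$ is strictly increasing, the choice $j=P_\delta(\ell)$ gives
\begin{equation}\label{level}
P_\delta(\ell)\,|\{\rho>\ell\}\cap(J\times B)|\le C\ell^{-1/4}\qquad\mbox{for all }\ell>0 .
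\end{equation}
We have $P_\delta(2\ell)\le2^{\max\{\gamma,2\}}P_\delta(\ell)$. Splitting into the sets $\{\rho\le1\}$ and $\{2^i<\rho\le2^{i+1}\}$, we obtain
\[
\int_{J\times B}P_\delta(\rho)\rho^\theta\le C+C\sum_{i\ge0}2^{i(\theta-\frac14)}\le C .
\]
This is \eqref{est1}. In particular, $\rho$ is bounded in $L^q(J\times B)$.

At a fixed time, H\"older's inequality on $B$ yields
\[
\|\rho u\|_{L^s}^2\le\|\rho\|_{L^q}\,\big\|\rho|u|^2\big\|_{L^1},\qquad
\int_B\big(\rho|u|^2\big)^r\le\big\|\rho|u|^2\big\|_{L^1}^{\frac{2r}5}\Big(\|\rho\|_{L^q}\|u\|_{L^6}^2\Big)^{\frac q{q+1}} .
\]
For the second inequality, note that $\frac{3r}5=\frac q{q+1}$ and $\frac{2r}5+\frac{3r}5\big(\frac1q+\frac13\big)=1$. The first inequality and \eqref{energy} give \eqref{est2}. We integrate the second one in time, using H\"older's inequality with exponents $q+1$ and $\frac{q+1}q$. Since $u$ is bounded in $L^2(0,T;L^6(\Omega))$, this gives \eqref{est3}.
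\end{proof}

\begin{Remark}\label{threshold}
The conditions $s>\frac65$ and $r>1$ are both equivalent to $q>\frac32$. They can be met with $\theta<\frac14$ exactly when $\gamma>\frac54$.
\end{Remark}

\section{Compactness and convergence results}

In this section we prove the following stability result, and we deduce Theorem \ref{main} from it.

\begin{Theorem}\label{stab}
Let $\frac54<\gamma\le\frac32$, and let $\delta_n\in[0,1]$ tend to $0$. Let $(\rho_n,u_n)$ be weak solutions with pressure $P_{\delta_n}$ and data $(\rho_{0,n},m_{0,n})$. Assume that
\[
\rho_{0,n}\to\rho_0,\quad m_{0,n}\to m_0\quad\mbox{in }L^1(\Omega),\qquad E_{\delta_n}(\rho_{0,n},m_{0,n})\to E_0(\rho_0,m_0)<\infty .
\]
Then, along a subsequence, $\rho_n\to\rho$ in $L^1(Q_T)$ and $u_n\rightharpoonup u$ in $L^2(0,T;H_0^1(\Omega))$, where $(\rho,u)$ is a weak solution with pressure $a\rho^\gamma$ and data $(\rho_0,m_0)$.
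\end{Theorem}

We fix $\theta<\frac14$ with $q=\gamma+\theta>\frac32$, so that $s>\frac65$ and $r>1$ in Proposition \ref{local}. We write $m_n=\rho_nu_n$ and $P_n=P_{\delta_n}(\rho_n)$, and we pass to subsequences without relabelling. A bar denotes a weak limit in $L^1_{\rm loc}(Q_T)$. As before, $J\Subset(0,T)$ is an open interval and $B\Subset\Omega$ is a ball.

\subsection{The convective term}

All products will be handled with the next lemma.

\begin{Lemma}\label{product}
Let $z_n$ be bounded in $L^\infty(J;L^{p_1}(B))\cap L^2(J;L^{p_2}(B))$, with $p_1>1$ and $p_2>\frac65$. Assume that $z_n(t)\to z(t)$ in $\cD'(B)$ for almost every $t\in J$. If $v_n\rightharpoonup v$ in $L^2(J;H^1(B))$, then $z_nv_n\to zv$ in $\cD'(J\times B)$.
\end{Lemma}

\begin{proof}
The embedding $L^{p_1}(B)\subset H^{-2}(B)$ is compact. So $z_n(t)\to z(t)$ in $H^{-2}(B)$ for almost every $t$, and $z_n\to z$ in $L^2(J;H^{-2}(B))$ by dominated convergence. The embedding $L^{p_2}(B)\subset H^{-1}(B)$ is also compact. Hence, for every $\varepsilon>0$,
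\[
\|z_n-z\|_{H^{-1}}\le\varepsilon\|z_n-z\|_{L^{p_2}}+C_\varepsilon\|z_n-z\|_{H^{-2}} .
\]
It follows that $z_n\to z$ in $L^2(J;H^{-1}(B))$. To conclude, observe that $\zeta v_n\rightharpoonup\zeta v$ in $L^2(J;H_0^1(B))$ for every $\zeta\in C_c^\infty(J\times B)$.
\end{proof}

\begin{Proposition}\label{limit}
There exist $\rho$ and $u$ such that $u_n\rightharpoonup u$ in $L^2(0,T;H_0^1(\Omega))$ and
\begin{equation}\label{weak}
\rho_n\to\rho\ \mbox{ in }C_w([0,T];L^\gamma(\Omega)),\qquad m_n\to m=\rho u\ \mbox{ in }C_w([0,T];L^{\frac{2\gamma}{\gamma+1}}(\Omega)).
\end{equation}
For some $p>1$ and all $J$ and $B$,
\begin{equation}\label{weak2}
m_n\otimes u_n\rightharpoonup m\otimes u,\qquad P_n\rightharpoonup\ov P=a\,\ov{\rho^\gamma}\qquad\mbox{in }L^p(J\times B).
\end{equation}
The continuity equation holds for $(\rho,u)$ in $\cD'((0,T)\times\R^3)$, and
\begin{equation}\label{limeq}
\partial_tm+\Div(m\otimes u)+\nabla\ov P=\Div\St(u)\qquad\mbox{in }\cD'(Q_T).
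\end{equation}
\end{Proposition}

\begin{proof}
By \eqref{energy}, $u_n$ is bounded in $L^2(0,T;H_0^1)$, $\rho_n$ in $L^\infty(0,T;L^\gamma)$ and $m_n$ in $L^\infty(0,T;L^{2\gamma/(\gamma+1)})$. Moreover, $m_n\otimes u_n$ and $P_n$ are bounded in $L^\infty(0,T;L^1)$. The equations then show that, for every $\phi\in C_c^\infty(\Omega)$, the time derivatives of $\int_\Omega\rho_n\phi$ and $\int_\Omega m_n\phi$ are bounded in $L^2(0,T)$. The Arzel\`a--Ascoli theorem gives the convergences in \eqref{weak}. Since $\gamma>\frac65$, Lemma \ref{product} applies to $z_n=\rho_n$ and shows that $m=\rho u$.

Thanks to \eqref{est2}, Lemma \ref{product} also applies to $z_n=m_n$. Together with \eqref{est3}, this yields the first convergence in \eqref{weak2}.

From $P_n\le C(1+\rho_n^2)$ and \eqref{est1} we see that $P_n$ is bounded in $L^{1+\theta/2}(J\times B)$. For every $\ell>0$, estimate \eqref{est1} also gives
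\[
\int_{J\times B}\delta_n\rho_n^2\le\delta_n\ell^2|Q_T|+C\ell^{-\theta}.
\]
Hence $\delta_n\rho_n^2\to0$ in $L^1(J\times B)$, and the second convergence in \eqref{weak2} follows. We can now pass to the limit in both equations.
\end{proof}

\subsection{The effective viscous flux}

Fix a smooth, concave and nondecreasing function $T_1$ on $[0,\infty)$ with $T_1(z)=z$ for $z\le1$ and $T_1(z)=2$ for $z\ge3$. For $k\in\mathbb N$, let $T_k(z)=kT_1(z/k)$. By \eqref{ren},
\begin{equation}\label{Tk}
\partial_tT_k(\rho_n)+\Div(T_k(\rho_n)u_n)=d_{k,n}:=\big(T_k(\rho_n)-\rho_nT_k'(\rho_n)\big)\Div u_n .
\end{equation}
For fixed $k$, the functions $d_{k,n}$ are bounded in $L^2(Q_T)$. Arguing as in Proposition \ref{limit} and taking a diagonal subsequence, we may assume that for every $k$
\[
T_k(\rho_n)\to b_k\ \mbox{ in }C_w([0,T];L^p(\Omega))\mbox{ for all }1<p<\infty,\qquad d_{k,n}\rightharpoonup d_k\ \mbox{ in }L^2(Q_T),
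\]
and that the other weak limits written below exist. By Lemma \ref{product}, $T_k(\rho_n)u_n\rightharpoonup b_ku$ in $L^2(Q_T)$. Hence
\begin{equation}\label{bk}
\partial_tb_k+\Div(b_ku)=d_k\qquad\mbox{in }\cD'((0,T)\times\R^3).
\end{equation}

\begin{Proposition}\label{flux}
For every $k$, almost everywhere in $Q_T$,
\begin{equation}\label{evf}
a\Big(\ov{\rho^\gamma T_k(\rho)}-\ov{\rho^\gamma}\,b_k\Big)=\nu\Big(\ov{T_k(\rho)\Div u}-b_k\Div u\Big).
\end{equation}
\end{Proposition}

\begin{proof}
Let $\zeta\in C_c^\infty(J\times B)$ and $w_n=\zeta T_k(\rho_n)$. By \eqref{Tk},
\[
\partial_tw_n+\Div(w_nu_n)=f_n:=\zeta d_{k,n}+T_k(\rho_n)(\zeta_t+u_n\cdot\nabla\zeta).
\]
The field $A_n=\cA[w_n]$ thus satisfies
\[
\nabla A_n=\cR[w_n],\qquad \Div A_n=w_n,\qquad \partial_tA_n=\cA[f_n]-\cR[w_nu_n].
\]
In particular, $\zeta A_n\in L^\infty(J;W^{1,p}(B))$ for every finite $p$, and $\partial_t(\zeta A_n)\in L^2(J;L^6(B))$. By \eqref{est2}, \eqref{weak2} and mollification, $\zeta A_n$ is an admissible test function in the momentum equation. We use the symmetry of $\cR$ and the identity $\int\nabla(\zeta u_n):\cR[w_n]=\int\Div(\zeta u_n)\,w_n$. The result is
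\begin{equation}\label{big}
\begin{aligned}
\int\zeta w_n\,(P_n-\nu\Div u_n)={}&-\int\zeta_t\,m_n\cdot A_n-\int\big(m_n\otimes u_n+P_nI-\St(u_n)\big):(A_n\otimes\nabla\zeta)\\
&-\int\zeta\,m_n\cdot\cA[f_n]+\mu\int\Big((u_n\cdot\nabla\zeta)\,w_n-(u_n\otimes\nabla\zeta):\cR[w_n]\Big)\\
&+\int u_n\cdot Z_n ,
\end{aligned}
\end{equation}
where the integrals are over $J\times B$ and
\[
Z_n=w_n\,\cR[\zeta m_n]-\cR[w_n]\,\zeta m_n .
\]
The same computation applies to \eqref{limeq} and \eqref{bk}. It gives \eqref{big} for $m$, $u$, $\ov P$ and for the functions $w=\zeta b_k$, $A$, $f$, $Z$ defined accordingly. Note that $f_n\rightharpoonup f$ in $L^2$.

We check that each term on the right of \eqref{big} converges to its counterpart. Since $\cA$ is compact from $L^4(B)$ into $C(\ov B)$, we have $A_n\to A$ uniformly on $J\times B$. With \eqref{weak} and \eqref{weak2}, this settles the first line.

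For the second line we apply Lemma \ref{product} three times. We take $z_n=m_n$ with $v_n=\cA[f_n]$, and then $z_n=w_n$ and $z_n=\cR[w_n]$ with $v_n=u_n$.

For the last line, observe that $w_n$ and $\cR[w_n]$ are bounded in $L^\infty(J;L^p(\R^3))$ for every $1<p<\infty$. Hence $Z_n$ is bounded in $L^\infty(J;L^{p_1}(B))$ for $p_1<\frac{2\gamma}{\gamma+1}$. By \eqref{est2}, it is also bounded in $L^2(J;L^{p_2}(B))$ for $\frac65<p_2<s$. Proposition \ref{comm} and \eqref{weak} give $Z_n(t)\to Z(t)$ in $\cD'(B)$ for every $t$. All the $Z_n$ vanish outside the support of $\zeta$, so Lemma \ref{product} yields $\int u_n\cdot Z_n\to\int u\cdot Z$.

We have shown that
\[
\lim_{n\to\infty}\int\zeta^2\,T_k(\rho_n)(P_n-\nu\Div u_n)=\int\zeta^2\,b_k\,(\ov P-\nu\Div u).
\]
Since $\delta_n\rho_n^2\to0$ in $L^1(J\times B)$ and $\zeta$ is arbitrary, \eqref{evf} follows.
\end{proof}

\subsection{Strong convergence of the density}

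The argument of this subsection is that of \cite{F1,FNP}.

\begin{Proposition}\label{strong}
The pair $(\rho,u)$ satisfies \eqref{ren}, and $\rho_n\to\rho$ in $L^1(Q_T)$.
\end{Proposition}

\begin{proof}
Unless otherwise indicated, norms are taken on $Q_T$.

\emph{Step 1: the oscillations are bounded.}
For $y,z\ge0$ we have $(z^\gamma-y^\gamma)(T_k(z)-T_k(y))\ge|T_k(z)-T_k(y)|^{\gamma+1}$. By convexity and concavity, $\ov{\rho^\gamma}\ge\rho^\gamma$ and $T_k(\rho)\ge b_k$. Let $\omega_k$ be the weak-$*$ limit of $|T_k(\rho_n)-T_k(\rho)|^{\gamma+1}$ in $L^\infty(Q_T)$. The weak limit of $(\rho_n^\gamma-\rho^\gamma)(T_k(\rho_n)-T_k(\rho))$ equals
\[
\ov{\rho^\gamma T_k(\rho)}-\ov{\rho^\gamma}\,b_k-\big(\ov{\rho^\gamma}-\rho^\gamma\big)\big(T_k(\rho)-b_k\big).
\]
Therefore \eqref{evf} implies
\begin{equation}\label{sign}
0\le a\,\omega_k\le\nu\Big(\ov{T_k(\rho)\Div u}-b_k\Div u\Big)\qquad\mbox{a.e. in }Q_T .
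\end{equation}
Put $O_k=\big(\int_{Q_T}\omega_k\big)^{1/(\gamma+1)}$. By weak lower semicontinuity,
\begin{equation}\label{osc}
\|T_k(\rho)-b_k\|_{L^{\gamma+1}}\le O_k,\qquad \limsup_{n\to\infty}\|T_k(\rho_n)-b_k\|_{L^{\gamma+1}}\le2O_k .
\end{equation}
Integrating \eqref{sign} and using $\gamma+1>2$, we find
\[
a\,O_k^{\gamma+1}\le\nu\lim_{n\to\infty}\int_{Q_T}\big(T_k(\rho_n)-b_k\big)\Div u_n\le C\,O_k .
\]
So $O_k$ is bounded independently of $k$. The bound on $\rho_n$ in $L^\gamma$ also gives
\begin{equation}\label{L1}
\|b_k-\rho\|_{L^1}+\|T_k(\rho)-\rho\|_{L^1}+\big\|T_k(\rho_n)\chi_{\{\rho_n\ge k\}}\big\|_{L^1}\le Ck^{1-\gamma}.
\end{equation}
Interpolating between \eqref{osc} and \eqref{L1}, we get
\begin{equation}\label{L2}
\lim_{k\to\infty}\|T_k(\rho)-b_k\|_{L^2}=0 .
\end{equation}

\emph{Step 2: the limit is renormalized.}
Let $\beta\in C^1([0,\infty))$ be constant on $[\ell,\infty)$, and let $F_k=\{b_k\le\ell\}\subset Q_T$. We apply Proposition \ref{transport}(1) to \eqref{bk} and let $k\to\infty$. By \eqref{L1}, the left-hand side converges to that of \eqref{ren}. It remains to show that $\beta'(b_k)d_k\to0$ in $L^1$.

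Since $0\le T_k(z)-zT_k'(z)\le T_k(z)\chi_{\{z\ge k\}}$,
\[
\|\beta'(b_k)d_k\|_{L^1}\le C\|d_k\|_{L^1(F_k)}\le C\limsup_{n\to\infty}\big\|T_k(\rho_n)\chi_{\{\rho_n\ge k\}}\big\|_{L^2(F_k)} .
\]
By \eqref{osc}, $\limsup_n\|T_k(\rho_n)\|_{L^{\gamma+1}(F_k)}$ is bounded independently of $k$. Interpolation with \eqref{L1} shows that the right-hand side tends to $0$. So \eqref{ren} holds, and $\rho\in C([0,T];L^1(\Omega))$ by Proposition \ref{transport}(2). The same continuity holds for each $\rho_n$.

\emph{Step 3: the oscillations vanish.}
Let $L_k(z)=z\int_1^zT_k(y)y^{-2}dy$. Then $zL_k'-L_k=T_k$, and $L_k$ is affine for $z\ge3k$. We can use $L_k$ in \eqref{ren}: first replace $T_k$ by a function that vanishes near $0$, add a multiple of the continuity equation, and then pass to the limit. Integrating in space and time, we obtain for every $t\in[0,T]$
\[
\int_\Omega L_k(\rho(t))+\int_0^t\!\!\int_\Omega T_k(\rho)\Div u=\int_\Omega L_k(\rho_0),
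\]
and the same identity for $(\rho_n,u_n)$. We subtract the two and use $\rho_{0,n}\to\rho_0$ in $L^1(\Omega)$. By \eqref{sign},
\begin{align*}
\lim_{n\to\infty}\int_\Omega\big(L_k(\rho_n(t))-L_k(\rho(t))\big)&=\int_0^t\!\!\int_\Omega\Big(T_k(\rho)\Div u-\ov{T_k(\rho)\Div u}\Big)\\
&\le\int_0^t\!\!\int_\Omega\big(T_k(\rho)-b_k\big)\Div u .
\end{align*}
By \eqref{L2}, the last integral tends to $0$ as $k\to\infty$. Moreover, $L_k(z)=z\log z$ for $z\le k$, and $0\le L_k(z)\le z\log z$ for $z\ge k$. So $L_k(\rho_n(t))-\rho_n(t)\log\rho_n(t)$ tends to $0$ in $L^1(\Omega)$ as $k\to\infty$, uniformly in $n$, and likewise for $\rho$. We conclude that
\[
\limsup_{n\to\infty}\int_\Omega\rho_n(t)\log\rho_n(t)\le\int_\Omega\rho(t)\log\rho(t).
\]
Since $\rho_n(t)\rightharpoonup\rho(t)$ in $L^\gamma(\Omega)$ and $z\log z$ is strictly convex, $\rho_n(t)\to\rho(t)$ in $L^1(\Omega)$ for every $t$. Dominated convergence completes the proof.
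\end{proof}

\subsection{Existence of solutions}

\begin{proof}[Proof of Theorem \ref{stab}]
By Proposition \ref{strong} and \eqref{weak2}, $\ov P=a\rho^\gamma$. So \eqref{limeq} is the momentum equation. Conditions (1) and (2) of Definition \ref{def} follow from Propositions \ref{limit} and \ref{strong}. Finally, $E_{\delta_n}\ge E_0$, and both $E_0$ and the dissipation are convex and weakly lower semicontinuous. Hence \eqref{energy} passes to the limit by \eqref{weak}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For $\gamma>\frac32$ this is the theorem of \cite{FNP}. Let $\frac54<\gamma\le\frac32$, and put
\[
\delta_n=n^{-3},\qquad \rho_{0,n}=\min\{\rho_0,n\},\qquad m_{0,n}=\frac{\rho_{0,n}}{\rho_0}\,m_0 ,
\]
with $m_{0,n}=0$ where $\rho_0=0$. These data converge to $(\rho_0,m_0)$ in $L^1(\Omega)$. Since $\delta_n\int_\Omega\rho_{0,n}^2\le|\Omega|/n$, their energies converge to $E_0(\rho_0,m_0)$. Proposition \ref{approx} provides weak solutions with pressure $P_{\delta_n}$, and Theorem \ref{stab} applies to them.
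\end{proof}

\section{Results on further regularity}

The test functions of Section 3 are of class $C^1$, so the estimates do not depend on how a solution was constructed.

\begin{Theorem}\label{reg}
Let $\gamma>1$, let $(\rho,u)$ be any weak solution to \eqref{NS} with $P(\rho)=a\rho^\gamma$, and let $\Sigma\subset Q_T$ be compact. Then $\rho\in M^{\gamma+\frac14}(\Sigma)$. If $\gamma>\frac54$, then also
\[
\rho|u|^2\in L^r(\Sigma)\qquad\mbox{for every }\ 1\le r<\frac{5(4\gamma+1)}{3(4\gamma+5)} .
\]
The corresponding norms are bounded in terms of the initial energy, $r$, $\Sigma$, $Q_T$ and $a,\gamma,\mu,\lambda$.
\end{Theorem}

\begin{proof}
Cover $\Sigma$ with finitely many cylinders $J\times B$. The first assertion is \eqref{level} with $\delta=0$. The second one is \eqref{est3} with $\theta$ close to $\frac14$.
\end{proof}

\begin{Remark}
For air, Theorem \ref{reg} gives $\rho\in M^{33/20}_{\rm loc}(Q_T)$ and $\rho|u|^2\in L^r_{\rm loc}(Q_T)$ for $r<55/53$. The theorem also adds information in part of the range E2, because $\frac14>\frac23\gamma-1$ whenever $\gamma<\frac{15}8$. For instance, the density is locally square integrable as soon as $\gamma>\frac74$, whereas the classical estimate requires $\gamma\ge\frac95$. Unlike the classical estimate, ours does not reach the boundary.
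\end{Remark}

\begin{Remark}
For $1<\gamma\le\frac54$, the bound on the density still prevents the pressure from concentrating inside $Q_T$. It is too weak to do the same for $\rho u\otimes u$, and we do not obtain existence in that range. We do not claim that $\frac54$ is optimal.
\end{Remark}

\begin{thebibliography}{99}

\bibitem{BBG} Ph. B\'enilan, L. Boccardo, T. Gallou\"et, R. Gariepy, M. Pierre \& J.L. V\'azquez, An $L^1$-theory of existence and uniqueness of solutions of nonlinear elliptic equations, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 22 (1995), 241--273.

\bibitem{BJ} D. Bresch \& P.-E. Jabin, Global existence of weak solutions for compressible Navier--Stokes equations: thermodynamically unstable pressure and anisotropic viscous stress tensor, Ann. of Math. (2) 188 (2018), 577--684.

\bibitem{C1} L.A. Caffarelli, Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation, Ann. of Math. (2) 131 (1990), 135--150.

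\bibitem{C2} L.A. Caffarelli, Some regularity properties of solutions of Monge Amp\`ere equation, Comm. Pure Appl. Math. 44 (1991), 965--969.

\bibitem{CE} D. Cordero-Erausquin, Sur le transport de mesures p\'eriodiques, C. R. Acad. Sci. Paris S\'er. I Math. 329 (1999), 199--202.

\bibitem{DL} R.J. DiPerna \& P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, Invent. Math. 98 (1989), 511--547.

\bibitem{F1} E. Feireisl, On compactness of solutions to the compressible isentropic Navier--Stokes equations when the density is not square integrable, Comment. Math. Univ. Carolin. 42 (2001), 83--98.

\bibitem{F2} E. Feireisl, Compressible Navier--Stokes equations with a non-monotone pressure law, J. Differential Equations 184 (2002), 97--108.

\bibitem{F3} E. Feireisl, Dynamics of Viscous Compressible Fluids, Oxford University Press, 2004.

\bibitem{FGSW} E. Feireisl, P. Gwiazda, A. \'Swierczewska-Gwiazda \& E. Wiedemann, Dissipative measure-valued solutions to the compressible Navier--Stokes system, Calc. Var. Partial Differential Equations 55 (2016), Art. 141.

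\bibitem{FNP} E. Feireisl, A. Novotn\'y \& H. Petzeltov\'a, On the existence of globally defined weak solutions to the Navier--Stokes equations, J. Math. Fluid Mech. 3 (2001), 358--392.

\bibitem{GMP} N. Grenon, F. Murat \& A. Porretta, A priori estimates and existence for elliptic equations with gradient dependent terms, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 13 (2014), 137--205.

\bibitem{H1} X. Hu, Hausdorff dimension of concentration for isentropic compressible Navier--Stokes equations, Arch. Ration. Mech. Anal. 234 (2019), 375--416.

\bibitem{H2} X. Hu, Weak solutions for compressible isentropic Navier--Stokes equations in three dimensions, Arch. Ration. Mech. Anal. 242 (2021), 1907--1945.

\bibitem{JZ1} S. Jiang \& P. Zhang, On spherically symmetric solutions of the compressible isentropic Navier--Stokes equations, Comm. Math. Phys. 215 (2001), 559--581.

\bibitem{JZ2} S. Jiang \& P. Zhang, Axisymmetric solutions of the 3D Navier--Stokes equations for compressible isentropic fluids, J. Math. Pures Appl. (9) 82 (2003), 949--973.

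\bibitem{LMS} M. Latorre, M. Magliocca \& S. Segura de Le\'on, Regularizing effects concerning elliptic equations with a superlinear gradient term, arXiv preprint, October 2019.

\bibitem{Li} Y.Y. Li, Some existence results for fully nonlinear elliptic equations of Monge--Amp\`ere type, Comm. Pure Appl. Math. 43 (1990), 233--271.

\bibitem{L} P.-L. Lions, Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models, Oxford University Press, 1998.

\bibitem{M} J.-J. Moreau, Proximit\'e et dualit\'e dans un espace hilbertien, Bull. Soc. Math. France 93 (1965), 273--299.

\bibitem{PW1} P.I. Plotnikov \& W. Weigant, Isothermal Navier--Stokes equations and Radon transform, SIAM J. Math. Anal. 47 (2015), 626--653.

\bibitem{PW2} P.I. Plotnikov \& W. Weigant, Steady 3D viscous compressible flows with adiabatic exponent $\gamma\in(1,\infty)$, J. Math. Pures Appl. (9) 104 (2015), 58--82.

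\bibitem{S} D. Serre, Divergence-free positive symmetric tensors and fluid dynamics, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{VY} A.F. Vasseur \& C. Yu, Existence of global weak solutions for 3D degenerate compressible Navier--Stokes equations, Invent. Math. 206 (2016), 935--974.

\end{thebibliography}

\end{document}
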